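# The sample complexity of self-play in Markov games is Θ̃(H⁴S(A+B)/ε²)

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many episodes are needed to learn an ε-Nash equilibrium of an unknown zero-sum Markov game with horizon H, S states, and A and B actions? The best lower bound was Ω(H³S(A+B)/ε²), and the best upper bound linear in A+B was Õ(H⁵S(A+B)/ε²). We show that the correct exponent is 4. Our upper bound holds for all game sizes and all ε ∈ (0,H], and extends to coarse correlated equilibria of general-sum games. Our lower bound matches it up to logarithmic factors whenever S, A and B exceed a fixed polynomial in H. In particular, the rate achievable with a simulator cannot be achieved from episodes.

## 1. Introduction

### The problem

An episodic Markov game has horizon H, S states, a fixed initial state s₁, step-dependent transitions, and deterministic rewards in [0,1]. In the zero-sum case, the maximizer has A actions and receives r, and the minimizer has B actions and receives 1−r.

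A learner controls both players for K episodes and then outputs policies μ and ν, which may depend on the history. The pair is *ε-Nash* if

$$\sup_{\mu'}V^{\mu',\nu}(s_1)-\inf_{\nu'}V^{\mu,\nu'}(s_1)\le\varepsilon .$$

In an m-player general-sum game, a joint policy with shared randomness is an *ε-coarse correlated equilibrium* (ε-CCE) if no player gains more than ε by switching to a policy that has no access to that randomness.

### Best previous results

| Result | Episodes |
|---|---|
| Lower bound, inherited from MDPs [1, 2] | Ω(H³S(A+B)/ε²) |
| Nash-VI [3], and a model-free version [4] (leading term) | Õ(H³SAB/ε²) |
| V-learning [5, 6] | Õ(H⁵S(A+B)/ε²) |

For CCE, V-learning uses Õ(H⁵S maxᵢAᵢ/ε²) episodes [6].

Li, Chi, Wei and Chen [7] solved the problem when a simulator is available. They use Õ(H⁴S(A+B)/ε²) single transitions, which is the amount of data in Õ(H³S(A+B)/ε²) episodes.

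The gap in the episodic model is raised in [4, 6, 7]. Both [4] and [6] suggest that one factor of H might be removable from V-learning. The 2026 monograph [8] describes the statistical limits of online learning in Markov games as unsettled.

### New results

**Theorem 1 (lower bound).** There are absolute constants c, H₀ > 0 with the following property. Let H ≥ H₀, let S, A, B ≥ H³², and let 0 < ε ≤ cH. Suppose a learner outputs an ε-Nash pair with probability at least 0.9 on every zero-sum game of this size. Then, even if the rewards are known, it uses

$$K\ \ge\ c\,\frac{H^4S(A+B)}{\varepsilon^2\log^2H}$$

episodes.

**Theorem 2 (upper bound).** For every m-player Markov game, every ε ∈ (0,H] and every δ ∈ (0,1), the algorithm of Section 3 outputs an ε-CCE with probability at least 1−δ after

$$K=O\!\left(\frac{H^4S\max_iA_i}{\varepsilon^2}\,\iota^3\right),\qquad \iota=O\!\left(\log\frac{2mHSK\max_iA_i}{\delta}\right),$$

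episodes. In a two-player zero-sum game, it outputs an ε-Nash pair of Markov policies within the same bound.

So the minimax sample complexity is Θ̃(H⁴S(A+B)/ε²) in the range of Theorem 1. The marginals of an ε-CCE of a zero-sum game are 2ε-Nash, so the CCE bound is also tight, already for two players.

Theorem 1 needs some size condition, because the bound of [3] is smaller when min(A,B) ≪ H. We have not optimized the exponent 32, and we do not determine the exact rate for games below that size.

### The method

McMahan, Artiglio and Xie [9], extending [10] from MDPs to games, show that taking a worst case over an uncertainty set is the same as subtracting a regularizer, namely the support function of the set. Parts of both proofs can be described in similar terms.

- **Lower bound.** The minimizer's actions form an uncertainty set, so the maximizer faces an unknown regularizer. We store data in that regularizer. The continuation values select the point at which it is evaluated, so a state acts as an addressable memory. This lets us force Ω(H) successive searches through the same states.
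- **Upper bound.** Each player replaces its statistical uncertainty by two regularizers: a log-barrier on its own policy and a variance term on its own values. Neither involves the joint action space.

Other borrowed ideas are credited where they appear. The proofs assume only backward induction, the chain rule for KL divergence, Pinsker's inequality and Ville's inequality. Sections 2 and 3 are independent and have separate notation.

## 2. The lower bound

By symmetry, assume B ≥ A. Throughout, H is large and o(1) refers to H → ∞.

**Outline.** We hide a chain of pointers p₁, …, p_R, with R = Θ(H). The pointer p_j is the answer to a puzzle stored at address p_{j−1}. Giving each puzzle its own S/R states would gain nothing, so all puzzles must share the same states.

The obstacle is that a state has only one value, so it can serve only one puzzle. We therefore use AND–OR puzzles, whose answers have small certificates, and we make the certificates of different puzzles disjoint. *Flags* tell each state which puzzle to serve. The flags of puzzle j are stored at address p_j, so the learner cannot read them before solving that puzzle. This last device is the "cheat sheet" of query complexity [11, 12].

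### 2.1 Circuits and registers

A *circuit* is a layered directed graph of gates. Gates of height 0 have value 0. A gate of height d ≥ 1 assigns to each action pair (a,b) an input gate of height d−1 and an offset g ∈ [−4,4]. Its value is the value of the matrix game with entries (value of the input) + g, where the row player maximizes.

In a *max gate* the entry depends only on a, and in a *min gate* only on b. Surplus actions duplicate existing ones.

A *register* of width w has a set of *addresses*, and one input σ_c for each address c, called its *selector*. The register is a min gate over w gates called *probes*. Probe e has a row for each address c, a column for each b ∈ [B], and entries

$$\sigma_c+g(e,c,b),\qquad g(e,c,b)\in\{-1,+1\}.$$

The wB offsets with a given address form a *cell*. In an *unmarked* cell they all equal +1. In a *marked* cell exactly one of them, the *needle*, equals −1.

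**Lemma 1.** Suppose σ_{c\*} ≥ σ_c + 2 for all c ≠ c\*. Then the register has value σ_{c\*} − 1 if cell c\* is marked, and σ_{c\*} + 1 otherwise.

*Proof.* In a regularized form like that of [9], probe e has value

$$\max_\mu\ \langle\mu,\sigma\rangle-\Omega_e(\mu),\qquad \Omega_e(\mu)=\max_b\,\langle-\mu,g(e,\cdot,b)\rangle .$$

The support function Ω_e is 1-Lipschitz in the ℓ₁ norm. Moving mass x away from c\* therefore changes Ω_e by at most 2x, while it lowers ⟨μ,σ⟩ by at least 2x. So the pure row c\* is optimal, with value σ_{c\*} + min_b g(e,c\*,b). Now minimize over e. ∎

### 2.2 The circuit

Set

$$R=\lfloor H/250\rfloor,\quad T=12R,\quad q=H^6,\quad Q=2^\ell\in[H^{17},2H^{17}),\quad W=H^2Q .$$

The circuit has *rounds* t = 0, …, T−1. Round t computes certain gates, the *signals* at time t+1, from the signals at time t. All signals at time 0 equal 0.

There are *tiers* j = 1, …, R. Tier j is *active* in the rounds t ≥ t_j, where t_j = 6(j−1).

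A *literal* is a pair λ = (i,v) ∈ [ℓ]×{0,1}. For p ∈ {0,1}^ℓ, write λ ∈ p if bit i of p equals v.

**Shared registers.** Every round has its own copy of G = 12ℓ²q² *shared registers* of width W. They are divided into 4ℓ² *pools* of 3q² registers each. Pools are indexed by triples (λ,k,v), where λ is a literal, k ∈ [ℓ] and v ∈ {0,1}.

For each round, active tier and pool, draw an independent uniformly random *layout*. A layout arranges the pool into q *rows*, each with q *clauses* of three registers. The layouts are revealed to the learner.

**Signals.** Tier j has the following signals:

- a signal y_{j,λ} for each literal λ;
- two *flags* z⁺_{j,τ,u} and z⁻_{j,τ,u} for each round τ ≥ t_j and each shared register u.

Write E_j(p) = min_{λ∈p} y_{j,λ}. In the description of round t below, signals on right-hand sides are taken at time t.

**(a) Selectors.** A shared register u in pool (λ,k,v) has addresses (j,p), where j is active and p ∈ {0,1}^ℓ. For j = 1 only the string p₀ := 0 is used. The selectors are

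$$\sigma_{u,j,p}=\min\Big\{\,y_{j,\lambda},\ \ E_{j-1}(p),\ \ z^+_{j,t,u}+2,\ \ \min_{i<j}\big(z^-_{i,t,u}-4\big)\Big\}.\tag{1}$$

The second and fourth terms are omitted for j = 1.

**(b) Updating y.** Signals of inactive tiers are copied. For an active tier j, use its layout of pool (λ,k,v) to define

$$\Gamma_{j,\lambda,k,v}=\max_{\text{rows}}\ \min_{\text{clauses in the row}}\ \max_{u\text{ in the clause}}\ \text{value}(u).$$

Then put

$$\Phi_{j,\lambda}=\max_{\xi\in\{0,1\}^\ell\text{ of odd parity}}\ \min_{k\in[\ell]}\Gamma_{j,\lambda,k,\xi_k},$$

$$y_{j,\lambda}(t+1)=\max\big\{y_{j,\lambda}-1,\ \min\{y_{j,\lambda}+1,\ \Phi_{j,\lambda}\}\big\}.\tag{2}$$

**(c) Updating flags.** A flag z of tier j is copied if t < t_j+2. Otherwise its new value is the value of a private register of width Q, with addresses p ∈ {0,1}^ℓ and selectors

$$\sigma_p=\min\{z,\ E_j(p)\}.\tag{3}$$

Finally, the *root* is a max gate over y_{R,(1,0)}(T) and y_{R,(1,1)}(T).

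**Size.** Each selector is a single min gate. After padding with copy gates, a round has depth 10, so the root has height D = 10T+1 ≤ H/2 − 1. Each gate has at most W ≤ min(A,B) inputs, and a path meets at most one probe per round.

In one round, the shared registers and their selectors use O(G(W+RQ)) gates. The at most 2RTG ≤ H²G flags use O(Q) gates each. Step (b) uses O(R(G+ℓQ)) gates. So each layer has at most

$$S_0=O(GW)=O(\ell^2q^2W)=O(H^{31}\log^2H)\tag{4}$$

gates.

### 2.3 The hidden marks

Draw independent uniform pointers p₁, …, p_R ∈ {0,1}^ℓ. For every cell, draw an independent uniform needle position, to be used if the cell is marked.

Process the tiers j = 1, …, R in order. For each round t ≥ t_j we choose marks and a *certificate* Z_{j,t}, which is a set of shared registers.

For each round t ≥ t_j and literal λ, draw fresh *shares* ξ\* ∈ {0,1}^ℓ. They are uniform subject to having odd parity exactly when λ ∈ p_j. Call pool (λ,k,v) *positive* if ξ\*_k = v, and *negative* otherwise.

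In a given pool, let U be the set of registers that lie in some Z_{i,t} with i < j. Call the layout *good* if no clause is contained in U and every row has at least q/2 clauses disjoint from U. If the layout is not good, declare *failure* and continue with U = ∅.

In each row, independently pick a uniform clause among those disjoint from U. To *mark a clause* means to mark the round-t cell with address (j,p_{j−1}) in each of its three registers.

- **Negative pool.** Mark all q picked clauses and put their registers in Z_{j,t}.
- **Positive pool.** Choose a uniform row ρ and mark the picked clauses of all other rows. From each clause of row ρ, put the first register outside U in Z_{j,t}.

Call z⁺_{j,τ,u} *true* if u ∈ Z_{j,τ}, and call z⁻_{j,τ,u} *true* if u ∉ Z_{j,τ}. For each false flag of tier j, mark the cell with address p_j in all its private registers. No other cells are marked.

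**Lemma 2.** Failure has probability o(1).

*Proof.* Fix a tier, a round and a pool. The set U is independent of this layout, and |U| ≤ 3qR. So any n given positions all lie in U with probability at most (R/q)ⁿ. In particular, some clause is contained in U with probability at most R³/q.

Let X be the number of registers of a given row that lie in U. Then E[X(X−1)] ≤ 9R², so P(X > q/2) = O(R²/q²). A union bound over rows shows that the layout is not good with probability O(R³/q).

There are at most 4ℓ²RT layouts, so the total is O(ℓ²H⁵/q) = o(1). ∎

### 2.4 What the circuit computes

Put α_j(t) = max{t−t_j, 0} and β_j(t) = max{t−t_j−2, 0}.

**Lemma 3.** If there is no failure, then at every time t:

- y_{j,λ} equals α_j(t) if λ ∈ p_j, and −α_j(t) otherwise;
- a flag of tier j equals β_j(t) if it is true, and −β_j(t) otherwise.

*Proof.* We use induction on t. The claim holds at t = 0, and it is preserved for copied signals. Assume it at time t. Then E_j(p) equals α_j for p = p_j and −α_j for every other p.

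*Flags.* Let t ≥ t_j+2, so that α_j = β_j+2. In (3), the selector at p_j equals z. Every other selector is at most −α_j ≤ z−2. By Lemma 1, a true flag increases by 1 and a false flag decreases by 1.

*Registers in certificates.* Without failure, the sets Z_{j,t} are disjoint for different j. Let u ∈ Z_{j,t} lie in a pool of literal λ, and write y = y_{j,λ} = ±α_j. We have

$$\beta_j\ge\alpha_j-2,\qquad\text{and}\qquad \alpha_i\ge\alpha_j+6,\quad \beta_i\ge\alpha_j+4\quad\text{for } i<j.$$

At the address (j,p_{j−1}), the last three terms of (1) are α_{j−1}, β_j+2 and min_{i<j}(β_i−4). Each is at least α_j, so this selector equals y.

Every other selector is at most −α_j−2, and hence at most y−2:

- At (j,p) with p ≠ p_{j−1}, we have E_{j−1}(p) = −α_{j−1}.
- At (i,p) with i < j, we have z⁺_{i,t,u}+2 = −β_i+2.
- At (i,p) with i > j, we have z⁻_{j,t,u}−4 = −β_j−4.

By Lemma 1, u has value y+1 if its pool is positive for tier j, and y−1 if it is negative.

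*The formulas.* Fix an active tier j. In a positive pool, every clause of row ρ contains a register of value y+1, so Γ ≥ y+1. In a negative pool, every row contains a clause whose registers all have value y−1, so Γ ≤ y−1. Both bounds hold whatever values the other registers take.

If λ ∈ p_j, the choice ξ = ξ\* gives Φ_{j,λ} ≥ y+1. Otherwise every ξ of odd parity differs from ξ\* in some coordinate, so Φ_{j,λ} ≤ y−1. Now (2) completes the induction. ∎

So, without failure, the two inputs of the root have values ±α_R(T), where α_R(T) ≥ 6R. The larger one identifies the first bit of p_R.

### 2.5 From circuits to a Markov game

Take J = ⌊(S−4)/S₀⌋ independent copies of the random circuit. By (4), J ≥ S/(2S₀). At step 1 the game moves to the root of a uniformly random copy, whatever the actions.

A gate of height d ≥ 1 is a state at step D+2−d. State labels are reused across steps, so S states suffice.

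There are three absorbing states: *good*, *bad* and *neutral*. All gates of height 0 are identified with the neutral state. Rewards are zero except in the last M = H−D−1 ≥ H/2 steps, when these three states pay 1, 0 and 1/2 respectively.

Let κ = 7ε/R, which is at most 1/4 if c is small, and let κ_d = κ(1−1/H)^d. At a gate of height d, an action pair with offset g leads to

- the good state with probability (1+κ_d g)/(2H);
- the bad state with probability (1−κ_d g)/(2H);
- the corresponding input gate with probability 1−1/H.

A gate of height d and circuit value x then has minimax value M/2 + Mκ_d x/(2H). This follows by induction on d, because an action pair with offset g and input value x′ is worth

$$\frac{M(1+\kappa_dg)}{2H}+\Big(1-\frac1H\Big)\Big(\frac M2+\frac{M\kappa_{d-1}x'}{2H}\Big)=\frac M2+\frac{M\kappa_d}{2H}(x'+g).$$

Since κ_D ≥ κ/2, choosing the wrong input at the root of a copy without failure loses at least

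$$\frac{M\kappa_D}{H}\cdot 6R\ \ge\ 10\varepsilon .\tag{5}$$

Only transitions out of probes are unknown to the learner. Call such a transition a *sample* of the offset used. The KL divergence between the laws of a sample for g = +1 and for g = −1 is, in either direction,

$$\frac{\kappa_d}{H}\log\frac{1+\kappa_d}{1-\kappa_d}\ \le\ \Lambda:=\frac{3\kappa^2}{H}=\Theta\Big(\frac{\varepsilon^2}{H^3}\Big).\tag{6}$$

### 2.6 The pointers must be learned one at a time

In this subsection the learner interacts with a single copy. Put

$$N=\Big\lfloor\frac{qWB}{256\Lambda}\Big\rfloor,\qquad K_0=\Big\lfloor\frac{qN}{16}\Big\rfloor=\Theta\Big(\frac{q^2WB}{\Lambda}\Big).$$

Fix a tier j, and condition on the layouts and on all earlier tiers. The *box* (t,λ,k) consists of the round-t cells with address (j,p_{j−1}) in the two pools (λ,k,0) and (λ,k,1). Its contents are generated from one share, which says which of the two pools is positive.

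**Lemma 4.** Consider any adaptive strategy that takes at most K₀ samples from a box. The laws of its transcript under the two values of the share are within total variation distance 1/4.

*Proof.* Let P₋ be the law when both pools are generated as negative. Fix one of the pools, and let P_ρ be the law when the needles in its row ρ are then erased. The law when that pool is positive is the average of P_ρ over ρ. By the triangle inequality, it suffices to show that the average of TV(P₋,P_ρ) is at most 1/8.

Let N_ρ be the number of samples taken in row ρ. Stop the strategy just before N_ρ would exceed N, and use primes for the laws of the stopped transcript.

Under P_ρ, the transcript is independent of the locations of the erased needles. Any given offset in row ρ is one of them with probability at most 2/(qWB). By convexity of KL, the chain rule and (6),

$$\mathrm{KL}(P'_\rho\,\|\,P'_-)\le\frac{2N\Lambda}{qWB}\le\frac1{128}.$$

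Pinsker's inequality gives TV(P′_ρ,P′₋) ≤ 1/16. Coupling the stopped transcripts gives

$$\mathrm{TV}(P_-,P_\rho)\le \tfrac1{16}+P_-(N_\rho>N).$$

Since Σ_ρ N_ρ ≤ K₀, the last term has average at most K₀/(qN) ≤ 1/16. ∎

Give each cell a *level* and a *key*:

- A shared cell with address (j,p) has level j and key p.
- A cell with address p in a flag register of tier j has level j+1 and key p.

A cell of level i can be marked only if its key is p_{i−1}.

Split RK₀ episodes into R *phases* of K₀ episodes each. In the *ideal experiment*, all needles of level greater than j are erased during phase j. In that experiment, the transcript through phase j is independent of p_{j+1}, …, p_R. We regard the layouts and the learner's random coins as part of the transcript.

The next proof is a version of the XOR lemma for decision trees with a separate budget for each instance [13].

**Lemma 5.** In the ideal experiment, a guess of p_j made by the end of phase j is correct with probability at most 2/Q. A guess of its first bit is correct with probability at most 1/2 + 1/Q.

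*Proof.* Condition on the earlier tiers, the transcript of the earlier phases, and the needle positions outside the boxes of tier j. Then p_j is still uniform, and every observation in phase j outside these boxes has a known law. Each box is sampled at most once per episode, hence at most K₀ times in the phase.

Let P₀ be the reference law in which all shares of tier j are independent uniform bits. Under P₀ the boxes are independent. They remain independent given the transcript, because its likelihood factorizes over boxes.

For a box b, let γ_b be the posterior mean of (−1)^{share}. It depends only on the samples from b. Given those samples, let F_b be the largest expected final value of |γ_b| that any strategy can reach by continuing to sample b, up to K₀ samples in total. Then:

- |γ_b| ≤ F_b at all times;
- a further sample from b does not increase F_b in expectation;
- initially F_b ≤ 1/4, since E|γ_b| is exactly the total variation distance in Lemma 4.

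Each observation changes at most one F_b. So for each pair (t,λ), the product ∏_k F_{(t,λ,k)} is a supermartingale. At the end of the phase,

$$\mathbb E_0\prod_{k=1}^{\ell}|\gamma_{(t,\lambda,k)}|\le4^{-\ell}=Q^{-2}.$$

The law given p_j = p is P₀ conditioned on one parity constraint for each pair (t,λ). By Bayes' rule, the likelihood ratio of the transcript with respect to P₀ is

$$\prod_{t,\lambda}\Big(1\pm\prod_k\gamma_{(t,\lambda,k)}\Big)\ \ge\ 1-\sum_{t,\lambda}\prod_k|\gamma_{(t,\lambda,k)}| ,$$

where the signs depend on p. So for every p, the transcript law is within total variation distance 2ℓT/Q² ≤ 1/Q of its law under P₀. The latter does not depend on p, and both claims follow. ∎

**Lemma 6.** In the real experiment, a learner that uses at most RK₀ episodes guesses the first bit of p_R with probability at most 1/2 + o(1).

*Proof.* Work in the ideal experiment. Fix an episode of phase j and a round, and consider the offset sampled there, if any. It can be an erased needle only if its cell has some level i > j and key p_{i−1}.

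The case i = j+1 has probability at most 2/Q, by Lemma 5. The cases i > j+1 together have probability at most 1/Q, since those pointers are independent of the transcript.

Needle positions at levels above j are independent of the pointers and of the transcript so far, and every cell has at least QB offsets. So the sampled offset is an erased needle with probability at most 3/(Q²B).

The two experiments differ only at erased needles. For the joint laws of the hidden variables and the transcript, the chain rule gives

$$\mathrm{KL}(\text{ideal}\,\|\,\text{real})\le\Lambda\cdot RK_0T\cdot\frac3{Q^2B}\le\frac{RTq^2W}{Q^2}\le\frac{H^{16}}{Q}\le\frac1H .$$

Now apply Pinsker's inequality and Lemma 5 with j = R. ∎

### 2.7 Proof of Theorem 1

Run the learner for K episodes on the game with J copies, and let (μ,ν) be its output. Let I be a uniformly random copy. Simulate μ through step 1, with the minimizer playing its first action, and then draw μ's action at the root of copy I. Read this action as a guess of the first bit of p_R in that copy.

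If (μ,ν) is ε-Nash, then μ earns at least the minimax value minus ε against an optimal minimizer. By (5), the conditional probability that the guess is wrong and copy I has no failure is then at most 0.1. With Lemma 2, the guess is correct with overall probability at least 0.8 − o(1).

The expected number of training episodes that enter copy I is K/J. It exceeds 20K/J with probability at most 0.05.

We can therefore build a learner for a single copy. It places that copy at position I, simulates the other copies itself, and gives up if it needs more than 20K/J real episodes. Its guess is correct with probability at least 0.75 − o(1). Lemma 6 forces 20K/J > RK₀. By (4) and (6),

$$K>\frac{JRK_0}{20}=\Omega\Big(\frac{S}{\ell^2q^2W}\cdot H\cdot\frac{q^2WB\,H^3}{\varepsilon^2}\Big)=\Omega\Big(\frac{H^4SB}{\varepsilon^2\log^2H}\Big).$$

Since B ≥ (A+B)/2, this proves the theorem. ∎

## 3. The upper bound

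In this section A = maxᵢAᵢ. Fix 0 < η ≤ 1/(4H) and ι ≥ 2 + log₂(AK), and put β = 50Aι²/η.

For numbers X₁, …, X_n, write X̄ for their mean and Var(X) = n⁻¹Σ(X_t−X̄)². Our value estimates use the regularized mean X̄ + η Var(X). It is the dual form of a χ²-penalized perturbation of the observed transitions:

$$\bar X+\eta\operatorname{Var}(X)=\max_{w\in\mathbb R^n,\ \sum_t w_t=1}\Big\{\sum_tw_tX_t-\frac n{4\eta}\sum_t\big(w_t-\tfrac1n\big)^2\Big\}.$$

### 3.1 A bandit lemma

Consider a bandit problem with at most A arms. In round t the learner draws a_t from a distribution p_t and observes X_t ∈ [0,H]. Given the past and a_t = a, the mean of X_t is x_t(a). The vector x_t may depend arbitrarily on the past.

We need a high-probability regret bound that involves only the variance of the rewards actually received. The algorithm uses the log-barrier regularizer, as in [14]. It adds a bonus each time an arm's probability reaches a new low, in the spirit of [15, 16].

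**Lemma 7.** There is an algorithm such that, with probability at least 1 − Aιe^{−ι}, for all n ≤ K and all arms a,

$$\frac1n\sum_{t\le n}x_t(a)\le\bar X+\eta\operatorname{Var}(X)+\frac\beta n .$$

*Proof.* It suffices to treat exactly A arms. Let θ = η/4, α = θ/(8ι), and let 𝒟 be the set of distributions with p(a) ≥ 1/(AK) for all a. Define

$$\Psi(G)=\max_{p\in\mathcal D}\Big\{\langle p,G\rangle+\frac1\alpha\sum_a\log p(a)\Big\}.$$

Let m_t be the mean of X₁, …, X_{t−1}, with m₁ = 0. Put Y_t = X_t − m_t and y_t(a) = x_t(a) − m_t.

The algorithm starts from G₀ = 0 and plays the maximizer p_t in Ψ(G_{t−1}). Let ρ_t(a) be the least power of two that is at least max_{τ≤t} 1/p_τ(a), and let ρ₀(a) = 0. For t ≥ 1, ρ_t(a) has at most ι possible values. The update is G_t = G_{t−1} + g_t, where

$$g_t(a)=\frac{\mathbf 1\{a_t=a\}(Y_t+\theta Y_t^2)}{p_t(a)}+\frac\iota\theta\big(\rho_t(a)-\rho_{t-1}(a)\big).$$

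We use the inequality

$$-z-\log(1-z)\le z^2\qquad(|z|\le1/2).\tag{7}$$

*Step 1: G_n is optimistic.* Fix an arm a and a possible value ρ of ρ_t(a). Put

$$Z_t=\frac{\theta Y_t\,\mathbf 1\{a_t=a\}\,\mathbf 1\{\rho_t(a)\le\rho\}}{\rho\,p_t(a)} .$$

Then |Z_t| ≤ θH ≤ 1/2. Write E_t for expectation given the past. By (7),

$$\mathbb E_t\,e^{-Z_t-Z_t^2}\le1-\mathbb E_tZ_t\le e^{-\mathbb E_tZ_t}.$$

By Ville's inequality, with probability at least 1−e^{−ι} we have Σ_{t≤n} E_tZ_t ≤ Σ_{t≤n}(Z_t+Z_t²) + ι for all n.

Take a union bound over a and ρ. Then choose ρ = ρ_n(a) and multiply by ρ/θ. Since ρp_t(a) ≥ 1 for t ≤ n, we obtain

$$\sum_{t\le n}y_t(a)\le G_n(a)\qquad\text{for all }a\text{ and }n.\tag{8}$$

*Step 2: Ψ grows slowly.* Put e_t(a) = (ι/θ) p_t(a)(ρ_t(a)−ρ_{t−1}(a)). This is nonzero for at most ι values of t per arm. When it is nonzero, ρ_t(a) ≤ 2/p_t(a), so e_t(a) ≤ 2ι/θ. It follows that z_a := αp_t(a)g_t(a) satisfies |z_a| ≤ 2αH + 1/4 ≤ 1/2.

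For p ∈ 𝒟, write r_a = p(a)/p_t(a). First-order optimality of p_t gives

$$\langle p,G_{t-1}\rangle+\frac1\alpha\sum_a\log p(a)\le\Psi(G_{t-1})-\frac1\alpha\sum_a(r_a-1-\log r_a).$$

Add ⟨p,g_t⟩ to both sides, and use sup_{r>0}{(r−1)z − (r−1−log r)} = −z − log(1−z). By (7),

$$\Psi(G_t)-\Psi(G_{t-1})\le\langle p_t,g_t\rangle+\alpha\sum_a\big(p_t(a)g_t(a)\big)^2\le Y_t+2\theta Y_t^2+2\sum_ae_t(a).$$

The last step uses |Y_t+θY_t²| ≤ 2|Y_t|, 8α ≤ θ and αe_t(a) ≤ 1/4. Since Ψ(0) ≤ 0, summing gives

$$\Psi(G_n)\le\sum_tY_t+2\theta\sum_tY_t^2+4A\iota^2/\theta .\tag{9}$$

*Step 3: comparison.* Evaluate the objective defining Ψ(G_n) at the distribution that puts mass 1−1/K on a and spreads the remaining mass uniformly over all arms. By (8),

$$\Psi(G_n)\ge\sum_ty_t(a)-2H-8A\iota^2/\theta .\tag{10}$$

The running-variance identity Σ_t (1−1/t)Y_t² = n Var(X) gives Σ_t Y_t² ≤ H² + 2n Var(X). Combining this with (9) and (10),

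$$\sum_t\big(x_t(a)-X_t\big)\le\eta n\operatorname{Var}(X)+\frac{\eta H^2}2+2H+\frac{48A\iota^2}\eta\le\eta n\operatorname{Var}(X)+\beta .\qquad∎$$

### 3.2 The algorithm

We use V-learning [6] in its stage-based form [17, 18]. The visits to each pair (h,s) are split into *stages* of lengths n₁ = H and n_{j+1} = ⌊(1+1/H)n_j⌋. Since n_{j+1} ≥ (1+1/(2H))n_j, each pair has O(Hι) stages.

Each player keeps an upper estimate U_h(s), initially H−h+1, and a lower estimate L_h(s), initially 0. Both vanish at step H+1. We omit the player's index where possible. A superscript k denotes the value at the start of episode k.

In each stage at (h,s), each player chooses its actions with a fresh, independently randomized copy of the algorithm of Lemma 7. After receiving reward r and seeing the next state s′, the player records

$$X=r+U_{h+1}(s'),\qquad X'=r+L_{h+1}(s'),$$

and feeds X to the bandit algorithm. At the end of a stage of length n, the player uses that stage's data to set

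$$U_h(s)=\min\{H-h+1,\ \bar X+\eta\operatorname{Var}(X)+\beta/n\},$$

$$L_h(s)=\max\{0,\ \bar X'-\eta\operatorname{Var}(X')-\beta/n\}.$$

By induction, every update satisfies 0 ≤ L_h(s) ≤ X̄′ ≤ X̄ ≤ U_h(s) ≤ H−h+1.

**Lemma 8.** On every run and for every player,

$$\sum_{k=1}^K\big(U_1^k-L_1^k\big)(s_1)=O\big(\eta H^2K+H^2SA\iota^3/\eta\big).$$

*Proof.* A quadratic change of variable cancels the variance terms. Let φ(v) = v + 2ηv² and ψ(v) = v − 2ηv². On [0,H] we have 1 ≤ φ′ ≤ 2 and 0 ≤ ψ′ ≤ 1.

The stage average of φ(X) is φ(X̄) + 2η Var(X), and the stage average of ψ(X′) is ψ(X̄′) − 2η Var(X′). So after an update,

$$\varphi(U_h(s))\le\operatorname{avg}\varphi(X)+2\beta/n,\qquad \psi(L_h(s))\ge\operatorname{avg}\psi(X')-\beta/n .$$

For r ∈ [0,1] and v ∈ [0,H−1], we also have φ(r+v) ≤ r + φ(v) + 4ηH and ψ(r+v) ≥ r + ψ(v) − 4ηH.

Put D_h^k = φ(U_h^k) − ψ(L_h^k), so that D_h^k ≥ U_h^k − L_h^k ≥ 0. Suppose the last stage completed at (h,s) before episode k consists of the episodes k₁, …, k_n. The rewards cancel, and we get

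$$D_h^k(s)\le\frac1n\sum_{t=1}^nD_{h+1}^{k_t}\big(s_{h+1}^{k_t}\big)+8\eta H+\frac{3\beta}n .\tag{11}$$

During the first stage, D_h^k(s) ≤ 2H.

Let Δ_h = Σ_k D_h^k(s_h^k). A stage of length n is used in (11) by at most (1+1/H)n later visits. Hence

$$\Delta_h\le(1+1/H)\Delta_{h+1}+8\eta HK+2SH^2+O(\beta SH\iota).$$

Unroll this from Δ_{H+1} = 0, using (1+1/H)^H ≤ e and H ≤ 1/η. ∎

### 3.3 Proof of Theorem 2

Apply Lemma 7 to every player and every stage. Also apply it, with a single arm, to the sequences H − X′_t. Taking ι to be a large constant times log(2mHSAK/δ), all these bounds hold together with probability at least 1−δ. Assume they do.

Consider a completed stage at (h,s), with episodes k₁, …, k_n. Let π^t be the product distribution played at its t-th visit. For each player i,

$$\max_{a_i}\frac1n\sum_t\mathbb E_{a_{-i}\sim\pi^t_{-i}}\big[r_{i,h}+P_hU_{h+1}^{k_t}\big](s,a_i,a_{-i})\le\bar X+\eta\operatorname{Var}(X)+\frac\beta n,\tag{12}$$

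$$\frac1n\sum_t\mathbb E_{a\sim\pi^t}\big[r_{i,h}+P_hL_{h+1}^{k_t}\big](s,a)\ge\bar X'-\eta\operatorname{Var}(X')-\frac\beta n .\tag{13}$$

Choose η = c′ε/H² for a small constant c′. This is admissible because ε ≤ H. By Lemma 8, some K = O(H⁴SAι³/ε²) ensures that, for every player,

$$\frac1K\sum_k\big(U_1^k-L_1^k\big)(s_1)\le\varepsilon/2 .\tag{14}$$

**General-sum games.** We output the certified policy of [5, 6]. It first draws a shared index k uniformly from [K]. At (h,s), it finds the last stage completed there before episode k and draws a uniform visit t of that stage, using shared randomness. It plays π^t and replaces k by k_t. If there is no such stage, all players act uniformly for the rest of the episode.

By (13) and backward induction, a player's value from (h,s) with index k is at least L_h^k(s).

By (12) and backward induction, a deviating player earns at most U_h^k(s). This holds even if the deviator is told the index k at the start of every step, because its action is independent of the fresh draw of t. The truncations cause no problem, since all values lie in [0,H−h+1].

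Averaging over the initial index and using (14) shows that the output is an ε-CCE.

**Zero-sum games.** We adapt the monotone technique of [6]. For each player i, let U\*_{i,h}(s) = min_k U^k_{i,h}(s). Define the opponent's Markov policy at (h,s) as the average of the opponent's action distributions over the stage that produced this minimum. If the minimum is H−h+1, choose that distribution arbitrarily.

In (12) we may replace each U^{k_t}_{h+1} by the smaller function U\*_{i,h+1}. Backward induction then shows that player i's best response to this Markov policy earns at most U\*_{i,1}(s₁).

The two rewards sum to 1, so the update rule gives L^k_{1,h} + L^k_{2,h} ≤ H−h+1 by induction. The Nash gap of the two Markov policies is therefore at most

$$U^*_{1,1}(s_1)+U^*_{2,1}(s_1)-H\ \le\ \sum_{i=1}^2\frac1K\sum_k\big(U^k_{i,1}-L^k_{i,1}\big)(s_1)\ \le\ \varepsilon .\qquad∎$$
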